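\documentclass[11pt,a4paper]{article}
\usepackage[leqno]{amsmath}
\usepackage{amssymb,amsthm}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\pa}{\partial}
\newcommand{\vr}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\av}[1]{\langle #1\rangle}

\title{On the periodic vibrations of a superlinear string without monotonicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study time-periodic solutions of $u_{tt}-u_{xx}+g(x,t,u)=0$ with fixed
ends, for periods commensurable with the length of the string. We show that
the classical monotonicity assumption on $g$ can be dropped for
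nonlinearities of power type. In particular, for every polynomial restoring
force of odd degree at least three with positive leading coefficient, and
every smooth periodic forcing term, there are infinitely many smooth periodic
solutions. The proof is variational. We modify the functional outside a ball
in the kernel of the wave operator, and an estimate along characteristics
shows that the cut-off is inactive at high levels.
\end{abstract}

\section{Introduction and main result}

This paper is concerned with the periodic motions of a nonlinear string with
fixed ends:
\begin{equation}\label{W}
\left\{
\begin{aligned}
&u_{tt}-u_{xx}+g(x,t,u)=0, && 0<x<\pi,\ t\in\R,\\
&u(0,t)=u(\pi,t)=0, && u(x,t+\om)=u(x,t).
\end{aligned}\right.
\end{equation}
The period $\om>0$ is a rational multiple of $\pi$, and $g$ is $\om$-periodic
in $t$. The basic case is $g=g_0(x,u)-f(x,t)$, where $g_0$ is a restoring
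force and $f$ an external force. The vibrations are called free if $f=0$ and
forced otherwise.

For these periods the operator $\Box=\pa_t^2-\pa_x^2$ has an
infinite-dimensional kernel, on which it provides no compactness. Since the
work of Rabinowitz \cite{R1}, the standard remedy has been to assume that $g$
is \emph{monotone} in $u$. Under this assumption, free vibrations of
superlinear strings were found in \cite{R2,BCN}, and free vibrations of
arbitrarily large amplitude in \cite{R4}. Tanaka \cite{T2} obtained infinitely
many forced vibrations for pure powers. We refer to \cite{Br} for a survey.

Whether monotonicity can be dispensed with is an old question; see \cite{Br}
and the introduction of \cite{BeBi}. The partial answers known to us are of
four kinds. Willem \cite{Wi} and Hofer \cite{Ho} solved the problem for a
dense, unspecified set of forcing terms, and Tanaka \cite{T1} proved a density
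theorem for superlinear nonlinearities. Coron \cite{Co} assumed a symmetry of
the data, such as invariance under $(x,t)\mapsto(\pi-x,t+\pi)$, which allows
one to work in a subspace that misses the kernel. Berti and Biasco \cite{BeBi}
treated classes of small non-monotone perturbations. For asymptotically linear
nonlinearities, solutions are known when the forcing term is large and not
flat on characteristics \cite{CCDS}, while in the doubly periodic setting
smooth data may admit no continuous solution \cite{CC}. As far as we know,
even for
\begin{equation}\label{phi4}
u_{tt}-u_{xx}+u^3-\mu u=f(x,t),\qquad \mu>0,
\end{equation}
it has remained open whether every smooth periodic $f$ produces a periodic
solution.

Put $G(x,t,u)=\int_0^u g(x,t,s)\,ds$. Our hypotheses are the following, where
$c_0,C_0$ are positive constants.
\begin{itemize}
\item[$(G_1)$] \emph{$g\in C^1([0,\pi]\times\R\times\R)$ and, for some $p>2$,
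\[
c_0|u|^{p-2}-C_0\le g_u\le C_0(1+|u|^{p-2}),\qquad
|g_x|+|g_t|\le C_0(1+|u|^{p-1});
\]}
\item[$(G_2)$] \emph{$\theta G\le ug+C_0$ for some $\theta>2$;}
\item[$(G_3)$] \emph{for some $r\in[1,2)$, one of the following holds for all
values of the variables:}
\begin{itemize}
\item[(a)] $|G(x,t,u)-G(x,t',u)|\le C_0(1+|u|^r)$;
\item[(b)] $|G(x,t,u)-G(x,t,-u)|\le C_0(1+|u|^r)$.
\end{itemize}
\end{itemize}
Examples, with arbitrary $C^1$ coefficients and forcing terms that are
$\om$-periodic in $t$, are
\[
g=\sum_{i=0}^{2l+1}a_i(x)u^i-f(x,t)\quad (l\ge1,\ a_{2l+1}>0)
\]
in case (a), and $g=a(x,t)|u|^{p-2}u-b(x,t)u-f(x,t)$ with $a>0$ in case (b).
Write $\Om=(0,\pi)\times(\R/\om\Z)$.

\begin{Thm}\label{main}
Let $\om/\pi$ be rational and assume $(G_1)$--$(G_3)$. Then:
\begin{enumerate}
\item Problem \eqref{W} has a sequence of weak solutions
$u_n\in C^1(\overline\Om)$, none of them constant in time, with
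$\int_\Om|u_n|^p\to\infty$.
\item If $g$ is of class $C^m$, $2\le m\le\infty$, then the $u_n$ are
classical solutions and belong to $C^m(\overline\Om)$.
\item The mean value of $g_u(x,t,u_n)$ over a closed characteristic tends to
$+\infty$ as $n\to\infty$, uniformly with respect to the characteristic.
\end{enumerate}
\end{Thm}

In particular, \eqref{phi4} has infinitely many smooth periodic solutions for
every $\mu$ and every smooth $\om$-periodic $f$. The theorem has two
limitations. Condition $(G_1)$ leaves $g$ arbitrary on any bounded range of
$u$, but it does not allow $g_u$ to keep changing sign as $|u|\to\infty$.
Condition $(G_3)$ is needed to produce high min-max levels, as it is in the
multiplicity results for monotone $g$ quoted above.

The form of our cut-off comes from the work of Ding and Xu \cite{DX} on a
Dirac--Klein--Gordon system. There a non-convex term destroys the concavity of
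the action along an infinite-dimensional subspace. They prove an a priori
bound, modify the functional by a cut-off outside the resulting ball, and show
that the relevant critical points do not see the modification. (Norm cut-offs
were used earlier, for instance in \cite{JL}.) We do the same in the kernel of
$\Box$, measured in the $H^1$ norm. Where the cut-off is active, it produces
the viscosity term introduced by Rabinowitz \cite{R2}.

In \cite{DX} concavity is recovered because a coupling constant is small. No
small parameter is available here, and its role is played by the large
amplitude of the solution. The main new point is the a priori estimate. The
integral of $G$ over a closed characteristic is almost independent of the
characteristic, by a form of the classical null energy identities (compare
\cite{LT}). This yields a pointwise bound on $u$ which forces the average of
$g_u$ to be positive on the characteristic where a maximum principle has to be
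applied. Averaged conditions along characteristics already occur in
\cite{BeBi,CCDS}, where they follow from assumptions on the data. The min-max
part of the proof adapts the theory of perturbed symmetric functionals of
Bahri and Berestycki \cite{BB} and Rabinowitz \cite{R3}, together with the
Morse index estimates of Bahri and Lions \cite{BL} and Tanaka \cite{T2}. We
give it in full, because the levels must be bounded independently of the
cut-off.

The paper is organized as follows. Section \ref{S2} sets up the functional and
proves the a priori estimate. Section \ref{S3} introduces the cut-off and the
topological tools. Theorem \ref{main} is proved in Section \ref{S4}.

\section{The variational framework}\label{S2}

\subsection{The functional setting and notations}

We write $|\cdot|_q$ for the norm of $L^q(\Om)$. The letters $c,C$ denote
positive constants that depend only on $g$ and $\om$. Conditions
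$(G_1)$--$(G_2)$ give
\begin{equation}\label{growth}
\begin{gathered}
|g|\le C(1+|u|^{p-1}),\qquad |G|+|G_x|+|G_t|\le C(1+|u|^p),\\
g\operatorname{sgn}u\ge|u|-C,\qquad
\min\{G,\ ug,\ ug-2G\}\ge c|u|^p-C .
\end{gathered}
\end{equation}

Fix positive integers $\alpha,\beta$ with $\beta\om=2\pi\alpha$. The functions
$\sin(jx)e^{2\pi ikt/\om}$, $j\ge1$, $k\in\Z$, are eigenfunctions of $-\Box$
with eigenvalues $\lambda_{jk}=(\beta k/\alpha)^2-j^2$. Let $N$ be the kernel
of $\Box$ in the real space $L^2(\Om)$, and $\Pi$ the orthogonal projection
onto $N$. We always write
\[
u=v+w,\qquad v=\Pi u,\qquad w=u^++u^-,
\]
where $u^\pm$ contains the modes with $\pm\lambda_{jk}>0$. Denoting the Fourier
coefficients of $u$ by $u_{jk}$, let $E=E^+\oplus E^-\oplus E^0$ be the Hilbert
space with norm
\[
\|u\|^2=\sum_{j,k}|\lambda_{jk}|\,|u_{jk}|^2+|v_t|_2^2,\qquad E^0=E\cap N .
\]

The number $\alpha^2|\lambda_{jk}|$ is the product of the integers
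$\big|\beta|k|-\alpha j\big|$ and $\beta|k|+\alpha j$, and each pair of
integers arises from at most four modes. Hence, for $\Lambda\ge2$ and $s>1$,
\begin{equation}\label{count}
\sum_{0<|\lambda_{jk}|\le\Lambda}|\lambda_{jk}|^{-1}\le C\log^2\Lambda,\qquad
\sum_{\lambda_{jk}\ne0}|\lambda_{jk}|^{-s}<\infty .
\end{equation}
If $z\in E^+\oplus E^-$ contains only modes with $|\lambda_{jk}|>\Lambda$, the
Hausdorff--Young and H\"older inequalities give
\begin{equation}\label{tail}
|z|_p^2\le C\Big(\sum_{|\lambda_{jk}|>\Lambda}
|\lambda_{jk}|^{-\frac p{p-2}}\Big)^{\frac{p-2}p}\|z\|^2
\le C\Lambda^{-1/p}\|z\|^2 .
\end{equation}

For a function $h$ on $\Om$ set
\[
M_\pm h(s)=\frac1\alpha\sum_{i=0}^{\alpha-1}\int_0^\pi h(x,s+2\pi i\mp x)\,dx,
\]
\[
[h]=M_+h+M_-h,\qquad \av h=M_+h-M_-h .
\]
These functions of $s$ have the periods $2\pi$ and $\om$. The number
$[h](s)/2\pi$ is the mean value of $h$ over the closed characteristic that
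starts at $(0,s)$ and is reflected at the ends of the string.

The elements of $N$ are the functions $v=\phi(t+x)-\phi(t-x)$, where $\phi$
has the periods $2\pi$ and $\om$ and mean value zero. We call $\phi$ the
\emph{profile} of $v$. One checks that
\[
\av v=2\pi\phi,\qquad \int_\Om hv=\int_0^\om\av h\phi\,ds,\qquad
\|v\|^2=2\pi\int_0^\om\phi'^2\,ds .
\]
Thus $\Pi h$ has the profile $\av h/2\pi$, and $\Pi$ is bounded on every
$L^q(\Om)$ and every $C^m(\overline\Om)$. Moreover $E^0$ embeds compactly into
$C(\overline\Om)$, so by \eqref{tail} the embedding $E\subset L^p(\Om)$ is
compact. The action
\[
\Phi(u)=\frac12\big(\|u^+\|^2-\|u^-\|^2\big)-\int_\Om G(x,t,u)
\]
belongs to $C^1(E,\R)$, and its critical points are weak solutions of
\eqref{W}.

\subsection{Technical results}

We start with a classical fact about the linear problem (cf.\ \cite{BCN,Br}).

\begin{Lem}\label{inverse}
Let $h\in L^{p/(p-1)}(\Om)$ with $\av h=0$, and let $w$ be the solution of
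$\Box w=h$, $\Pi w=0$, defined by its Fourier series. Then $w$ is continuous,
vanishes on $\pa\Om$, and $|w|_\infty\le C|h|_1$. If $h\in C^m(\overline\Om)$,
$m\ge0$, then $\|w\|_{C^{m+1}}\le C_m\|h\|_{C^m}$.
\end{Lem}

\begin{proof}
By density we may take $h$ smooth. The function
\[
I(x,t)=-\frac12\int_x^\pi\int_{t+x-y}^{t-x+y}h(y,\tau)\,d\tau\,dy
\]
satisfies $\Box I=h$ and $I(\pi,t)=0$. The average
$\bar I=\alpha^{-1}\sum_{i=0}^{\alpha-1}I(0,t+2\pi i)$ is constant, since its
derivative is $\av h/2$. Put
\[
\chi(t)=\frac1\alpha\sum_{i=0}^{\alpha-1}i\,\big(I(0,t+\pi+2\pi i)-\bar I\big).
\]
Summation by parts gives $\chi(t+\pi)-\chi(t-\pi)=I(0,t)-\bar I$. Hence
\[
w_0=I-\frac{\pi-x}{\pi}\,\bar I-\chi(t+\pi-x)+\chi(t-\pi+x)
\]
solves $\Box w_0=h$ and vanishes on $\pa\Om$, and $w=w_0-\Pi w_0$. The
estimates follow, because $|I|_\infty\le C|h|_1$ and $I_t$, $I_x$ are integrals
of $h$ along segments.
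\end{proof}

The cut-off will lead us to the equations
\begin{equation}\label{Pe}
\Box u+g(x,t,u)=\vr v_{tt},\qquad u=v+w\in E,\quad \vr\ge0,
\end{equation}
understood in the sense of Fourier coefficients. For a solution $u$, we denote
by $\phi$ the profile of $v$, and $g$, $G$ and their partial derivatives are
evaluated at $(x,t,u(x,t))$. Equation \eqref{Pe} is equivalent to
\begin{equation}\label{split}
\Box u=\Box w=\Pi g-g,\qquad 2\pi\vr\phi''=\av g .
\end{equation}
By Lemma \ref{inverse}, $u$ is continuous and vanishes on $\pa\Om$. Therefore
$\Box u$ is continuous, $w\in C^1(\overline\Om)$ and $u\in H^1(\Om)$. If
$\vr>0$, we obtain successively $\phi\in C^2$, $u\in C^1$, $\phi\in C^3$ and
$u\in C^2(\overline\Om)$.

\begin{Lem}\label{ident}
Every solution of \eqref{Pe} satisfies
\begin{align}
\big([G]-\pi\vr\phi'^2\big)'&=\tfrac12[G_t]+\tfrac12\av{G_x}
-\tfrac\vr4[v_t\,\Box u],\label{id1}\\
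2\pi\vr\phi'''&=[g_u]\phi'+\mathcal R,\label{id2}
\end{align}
where
\[
\begin{aligned}
\mathcal R(s)={}&\tfrac12\av{g_t+g_uw_t}(s)+\tfrac12[g_x+g_uw_x](s)\\
&+\frac1\alpha\sum_{i=0}^{\alpha-1}
\big(g(0,s+2\pi i,0)-g(\pi,s+\pi+2\pi i,0)\big).
\end{aligned}
\]
If $\vr=0$, the terms containing $\vr$ are omitted, $[G]$ is absolutely
continuous, and the identities hold almost everywhere.
\end{Lem}

\begin{proof}
Let $\pa_\pm=\pa_t\pm\pa_x$, so that $\Box=\pa_+\pa_-$ and
$\pa_\pm v=\pm2\phi'(t\pm x)$. For $k\in H^1(\Om)\cap C(\overline\Om)$ put
\[
Bk(s)=\frac1\alpha\sum_{i=0}^{\alpha-1}
\big(k(\pi,s+\pi+2\pi i)-k(0,s+2\pi i)\big).
\]
The field $\pa_\mp$ is tangent to the lines occurring in $M_\pm$, and sums over
$i$ are invariant under $s\mapsto s+2\pi$. Since
$\pa_t=\frac12(\pa_++\pa_-)$, we obtain
\begin{equation}\label{calc}
M_\pm\pa_\mp k=\mp Bk,\qquad
(M_\pm k)'=\tfrac12M_\pm\pa_\pm k\mp\tfrac12Bk .
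\end{equation}
With $k=g(x,t,u)$ this gives $\av g'=[g_u]\phi'+\mathcal R$, and \eqref{id2}
follows from \eqref{split}. With $k=G(x,t,u)$ it gives
\begin{equation}\label{Gprime}
[G]'=\tfrac12[G_t]+\tfrac12\av{G_x}
+\tfrac12\big(M_+(g\,\pa_+u)+M_-(g\,\pa_-u)\big).
\end{equation}

We insert $g=-\Box u+\vr v_{tt}$ into \eqref{Gprime}. Since $u_t=0$ on
$\pa\Om$,
\[
M_+(\Box u\,\pa_+u)+M_-(\Box u\,\pa_-u)
=\tfrac12B\big((\pa_-u)^2-(\pa_+u)^2\big)=0 .
\]
When $\vr=0$, we apply this to the mollifications of $u$ in $t$, which are of
class $C^2$, and pass to the limit. This proves \eqref{id1} for $\vr=0$. If
$\vr>0$, we also use $v_{tt}=\pm\phi''(t\pm x)+\frac12\pa_\mp v_t$ and the fact
that $v_t=0$ on $\pa\Om$. An integration by parts along the lines yields
\[
M_\pm(v_{tt}\,\pa_\pm u)=\pm\phi''M_\pm\pa_\pm u-\tfrac12M_\pm(v_t\,\Box u).
\]
By \eqref{calc}, $M_+\pa_+u-M_-\pa_-u=2\av u'=4\pi\phi'$. Hence the last term
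of \eqref{Gprime} equals $2\pi\vr\phi'\phi''-\frac\vr4[v_t\,\Box u]$.
\end{proof}

The next lemma replaces the monotonicity of $g$.

\begin{Lem}\label{mono}
Let $u$ solve \eqref{Pe}. Assume either that $\vr=0$ and $s_0$ is arbitrary, or
that $\vr>0$, $\vr|v_t\,\Box u|_\infty\le1$ and $s_0$ is a maximum point of
$|\phi'|$. Then
\begin{equation}\label{monoineq}
[g_u](s_0)\ge c\Big(\int_\Om|u|^p\Big)^{\frac{p-2}{p+2}}-C .
\end{equation}
\end{Lem}

\begin{proof}
Put $e(s)=1+[\,|u|^p\,](s)$ and $\bar e=\max e$. By \eqref{growth} there is a
constant $C_*$ with $c\,e\le[G]+C_*\le Ce$. Let
\[
H(s)=[G](s)+C_*+\pi\vr\big(\phi'(s_0)^2-\phi'(s)^2\big),
\]
the last term being omitted if $\vr=0$. Then $H\ge c\,e$, and \eqref{id1} gives
$|H'|\le Ce\le CH$. As $H$ is $\om$-periodic, Gronwall's lemma shows that
$\max H\le CH(s_0)$. Therefore
\begin{equation}\label{harnack}
\bar e\le Ce(s_0).
\end{equation}

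We next claim that
\begin{equation}\label{sup}
|u|_\infty\le C\,\bar e^{\,2/(p+2)} .
\end{equation}
Let $z=(x,t)\in\Om$ and $0<\ell\le\pi/4$. Put $\mathbf a=(1,1)$ and
$\mathbf b=(1,-1)$ if $x\le\pi/2$, and take the opposite vectors otherwise. For
$0\le\sigma,\tau\le\ell$,
\[
\begin{aligned}
u(z)={}&u(z+\sigma\mathbf a)+u(z+\tau\mathbf b)
-u(z+\sigma\mathbf a+\tau\mathbf b)\\
&-\int_0^\sigma\!\!\int_0^\tau
\Box u(z+\sigma'\mathbf a+\tau'\mathbf b)\,d\tau'd\sigma' .
\end{aligned}
\]
(For $\vr=0$ this again follows by mollification.) On a characteristic segment
whose $x$-projection has length $\ell$, H\"older's inequality gives
\[
\int|u|\,dx\le C\ell^{1-1/p}\bar e^{\,1/p},\qquad
\int|g|\,dx\le C\ell^{1/p}\bar e^{\,1-1/p}.
\]
Also $|\Pi g|_\infty\le C\bar e^{\,1-1/p}$. Averaging over $\sigma$ and $\tau$
and using \eqref{split}, we find
\[
|u(z)|\le C\ell^{-1/p}\bar e^{\,1/p}+C\ell^{1+1/p}\bar e^{\,1-1/p}.
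\]
The choice $\ell=\frac\pi4\bar e^{\,-(p-2)/(p+2)}$ proves \eqref{sup}.

Finally, $(G_1)$, \eqref{harnack} and \eqref{sup} imply
\[
[g_u](s_0)\ge c_0[\,|u|^{p-2}\,](s_0)-C
\ge c\,\frac{e(s_0)-1}{\bar e^{\,4/(p+2)}}-C
\ge c\,\bar e^{\,\frac{p-2}{p+2}}-C,
\]
and $\bar e\ge\frac2\om\int_\Om|u|^p$.
\end{proof}

We fix $L_0>0$ so large that the right-hand side of \eqref{monoineq} is at
least $1$ whenever $|u|_p^p\ge L_0$. We can now prove the a priori estimate
which determines the radius of the cut-off.

\begin{Lem}\label{apriori}
For every $L\ge L_0$ there is $T(L)>0$ with the following property. If $u$
solves \eqref{Pe} for some $\vr>0$ and $L_0\le|u|_p^p\le L$, then
$\|v\|^2<T(L)$.
\end{Lem}

\begin{proof}
We write $C_L$ for constants that may depend on $L$, but not on $\vr$ or $u$.
Lemma \ref{inverse} gives $|w|_\infty\le C_L$. Let $s$ be a maximum point of
$\phi$. Then $v\ge0$ on the lines occurring in $M_+(s)$, and $v\le0$ on those
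occurring in $M_-(s)$. By \eqref{growth} we have $g\ge v-C_L$ on the former and
$g\le v+C_L$ on the latter. Hence
\[
0\ge2\pi\vr\phi''(s)=\av g(s)\ge\av v(s)-C_L=2\pi\phi(s)-C_L .
\]
A minimum point is treated in the same way, so $|u|_\infty+\max|\phi|\le C_L$.
Now \eqref{split} and Lemma \ref{inverse} yield
\[
|\Box u|_\infty+\|w\|_{C^1}+\vr\max|\phi''|+\max|\mathcal R|\le C_L .
\]
From $\max\phi'^2\le4\max|\phi|\max|\phi''|$ we deduce
\begin{equation}\label{landau}
\max|\phi'|\le C_L\vr^{-1/2},\qquad
\vr|v_t\,\Box u|_\infty\le C_L\vr^{1/2}.
\end{equation}

Choose $\vr_L>0$ such that the last bound is at most $1$ for $\vr\le\vr_L$. If
$\vr>\vr_L$, then \eqref{landau} already bounds $\phi'$. If $\vr\le\vr_L$, let
$s_0$ be a maximum point of $|\phi'|$. Then $\phi'(s_0)\phi'''(s_0)\le0$, and
$[g_u](s_0)\ge1$ by Lemma \ref{mono}. Multiplying \eqref{id2} by $\phi'(s_0)$,
we obtain $|\phi'(s_0)|\le|\mathcal R(s_0)|\le C_L$. In both cases
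$\|v\|^2\le C_L$.
\end{proof}

\section{Preliminary results}\label{S3}

\subsection{A modification along the kernel}

Given $T>0$, take a smooth non-increasing $\eta:[0,\infty)\to[0,1]$ with
$\eta=1$ on $[0,T]$ and $\eta=0$ on $[T+1,\infty)$. Define
\[
\zeta(\tau)=(C_0+1)\int_0^\tau(1-\eta),\qquad
\widetilde\Phi_T(u)=\Phi(u)-\tfrac12\zeta(\|v\|^2).
\]
Then $\widetilde\Phi_T=\Phi$ where $\|v\|^2\le T$. Where $\|v\|^2\ge T+1$, the
new functional is uniformly concave along $E^0$, because $g_u\ge-C_0$ and
$|z|_2\le\|z\|$ for $z\in E^0$. Since $\zeta$ is convex and $\zeta(0)=0$,
\begin{equation}\label{zeta}
0\le\zeta(\tau)\le\tau\zeta'(\tau),\qquad
\zeta(\sigma^2\tau)\ge\sigma^2\zeta(\tau)\quad\text{for }\sigma\ge1 .
\end{equation}

Let $E_n$ be the space of real functions spanned by the modes with $j,|k|\le n$,
and let $J=J_{n,T}$ be the restriction of $\widetilde\Phi_T$ to $E_n$. It is of
class $C^2$, and by \eqref{growth} it tends to $-\infty$ at infinity. In what
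follows, $c$, $C$ and all numbered constants are independent of $n$ and $T$.

\begin{Lem}\label{limit}
Fix $T>0$ and $0\le a\le b$. Suppose that, for all large $n$, $u_n$ is a
critical point of $J_{n,T}$ with critical value in $[a,b]$. Then a subsequence
converges in $L^p(\Om)$ to a solution $u$ of \eqref{Pe} such that
\begin{equation}\label{window}
c_1a-C_1\le|u|_p^p\le C_1(b+1),
\end{equation}
and either $\vr=0$ or $\|v\|^2\ge T$.
\end{Lem}

\begin{proof}
Put $\vr_n=\zeta'(\|v_n\|^2)$, $g_n=g(x,t,u_n)$ and $G_n=G(x,t,u_n)$. Testing
with $v_n$ gives
\begin{equation}\label{testv}
\vr_n\|v_n\|^2=-\int_\Om g_nv_n\le C(1+|u_n|_p^p).
\end{equation}
Testing with $u_n$ gives
\[
J(u_n)=\int_\Om\big(\tfrac12g_nu_n-G_n\big)
+\tfrac12\big(\vr_n\|v_n\|^2-\zeta(\|v_n\|^2)\big).
\]
By \eqref{growth}, \eqref{zeta} and \eqref{testv}, the functions $u_n$ satisfy
\eqref{window}. Then $\|u_n^\pm\|^2=\pm\int_\Om g_nu_n^\pm$ shows that
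$u_n^\pm$ is bounded in $E$. So is $v_n$, by \eqref{testv}, since $\vr_n\ge1$
whenever $\|v_n\|^2\ge T+1$.

Along a subsequence, $\vr_n\to\vr$, $u_n\rightharpoonup u$ in $E$, and
$u_n\to u$ in $L^p(\Om)$. The limit satisfies \eqref{Pe} and \eqref{window}. If
$\vr>0$, then $\|v_n\|^2>T$ for large $n$. Moreover, by \eqref{testv} and
\eqref{Pe},
\[
\vr\lim\|v_n\|^2=-\int_\Om g(x,t,u)v=\vr\|v\|^2 .
\]
Hence $\|v\|^2\ge T$.
\end{proof}

\subsection{Estimates on the min-max levels}

In case (a) of $(G_3)$, let $\K=\C$ and let $\cG=\{\gamma\in\C:|\gamma|=1\}$
act on $E$ by time translations, $e^{i\vartheta}$ being the translation by
$\om\vartheta/2\pi$. In case (b), let $\K=\R$ and let $\cG=\{\pm1\}$ act by
multiplication. Put $\kappa=\dim_\R\K$. On $\K^l$ the group acts by scalar
multiplication, and $S(Z)$ denotes the unit sphere of a space $Z$.

The action on $E$ preserves $\|\cdot\|$, $|\cdot|_p$ and the subspaces
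\[
X_n=E_n\cap E^+,\qquad Y_n=E_n\cap(E^-\oplus E^0).
\]
All fixed points in $E_n$ lie in $Y_n$, because $\lambda_{j0}<0$. We write
$\dim X_n=\kappa d$, where $d=d_n\to\infty$, and set
\[
J^*(u)=\max_{\gamma\in\cG}J(\gamma u).
\]
The following lemma measures the lack of invariance of $J$.

\begin{Lem}\label{asym}
For all $u\in E_n$ and $1<\sigma\le2$,
\[
J^*(\sigma u)\le\sigma^2J(u)+C_2(\sigma-1)^{-r/(p-r)} .
\]
\end{Lem}

\begin{proof}
By \eqref{growth}, the derivative of $\tau\mapsto\tau^{-2}G(x,t,\tau u)$ is at
least $c|u|^p-C$ on $[1,2]$. Together with \eqref{zeta} this gives
\[
J(\sigma u)\le\sigma^2J(u)-c(\sigma-1)|u|_p^p+C .
\]
By $(G_3)$, $J^*(\sigma u)\le J(\sigma u)+C(1+|u|_r^r)$. Young's inequality
completes the proof.
\end{proof}

We next construct spheres of small codimension on which $J$ is large.

\begin{Lem}\label{sphere}
Let $3\le K<d$. There are $\rho>0$ and a continuous equivariant map
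$\psi:S(\K^{d-K+1})\to\{u\in X_n:\|u\|=\rho\}$ such that
\[
J\circ\psi\ge c_3\Big(\frac K{\log^2K}\Big)^{\frac p{p-2}}-C_3 .
\]
\end{Lem}

\begin{proof}
Consider the $C^2$ function $P(u)=|u|_p^p$ on the sphere $S(X_n)$, whose
dimension is $D=\kappa d-1$. At a critical point $u$, its Hessian is
\[
z\mapsto p\Big((p-1)\int_\Om|u|^{p-2}z^2-P(u)\|z\|^2\Big).
\]
Suppose that the Morse index of $u$ is at most $D-K+1$. Then there are
orthonormal $z_1,\dots,z_{K-1}\in X_n$ on which the Hessian is non-negative.
Summing and using H\"older's inequality, we get
\[
(K-1)|u|_p^2\le(p-1)\Big|\sum_iz_i^2\Big|_{p/2}.
\]
Write $z_i=z_i'+z_i''$, where $z_i'$ contains the modes with
$\lambda_{jk}\le K^p$. Bessel's inequality and \eqref{count} give
$\sum_i(z_i')^2\le C\log^2K$ pointwise, and \eqref{tail} gives
$\sum_i|z_i''|_p^2\le C$. Hence, with a suitable constant $C$,
\begin{equation}\label{index}
P(u)<\tfrac12\delta,\qquad\text{where }
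\delta=C\big(K^{-1}\log^2K\big)^{p/2}.
\end{equation}
In particular the invariant set $\Sigma=\{u\in S(X_n):P(u)<\delta\}$ contains
the minimum points of $P$.

We claim that every continuous map $\varphi:S^j\to\Sigma$ with $j\le D-K$
extends to a map of the disc into $\Sigma$. Choose $\delta'\in(\delta/2,\delta)$
with $\delta'>\max P\circ\varphi$. Let $\widetilde P$ be a smooth Morse
function, close to $P$ in $C^2$, for which $\delta'$ is a regular value. If the
approximation is good enough, then
\[
\varphi(S^j)\subset\Sigma':=\{\widetilde P\le\delta'\}\subset\Sigma .
\]
Also, by \eqref{index} and compactness, all critical points of $\widetilde P$
outside $\Sigma'$ have index at least $D-K+2$. Thus $S(X_n)$ is obtained from
$\Sigma'$, up to homotopy, by attaching cells of dimension greater than $j+1$
(see \cite[\S3]{Mi}). Since $j<D$, the map $\varphi$ extends to a disc in
$S(X_n)$, and this disc can be pushed into $\Sigma'$ relative to its boundary.
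The claim follows.

We now construct equivariant maps $\psi_i:S(\K^i)\to\Sigma$ by induction,
starting from an orbit in $\Sigma$ for $i=1$. If $i\le d-K$, then
$\kappa i-1\le D-K$, so $\psi_i$ has an extension $\bar\psi_i$ from the unit
ball of $\K^i$ into $\Sigma$. The formula
\[
\psi_{i+1}\big(\gamma(z,\sqrt{1-|z|^2})\big)=\gamma\,\bar\psi_i(z),
\qquad |z|\le1,\ \gamma\in\cG,
\]
defines a continuous equivariant map on $S(\K^{i+1})$.

Finally, for $u\in\Sigma$ we have
$J(\rho u)\ge\frac12\rho^2-C\rho^p\delta-C$. We choose $\rho$ with
$C\rho^{p-2}\delta=\frac14$ and put $\psi=\rho\,\psi_{d-K+1}$.
\end{proof}

We shall also use the Borsuk--Ulam theorem in the following form.

\begin{Thm}\label{BU}
Let $\cG$ act orthogonally on finite-dimensional spaces $Z_1$ and $Z_2$ with
the same fixed subspace $Z_0$, and let $\dim Z_1>\dim Z_2$. Then no continuous
equivariant map $S(Z_1)\to S(Z_2)$ is the identity on $S(Z_0)$.
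\end{Thm}

For $\cG=\{\pm1\}$ we need only the case $Z_0=\{0\}$, which is the classical
theorem. For the circle see \cite{FHR,Ni}; we recall the reason. The suspension
of such a map would pull back the Thom class of $Z_2$, in rational equivariant
cohomology, to a reduced class of degree $\dim Z_2$ on the one-point
compactification of $Z_1$. That class vanishes for degree reasons. Its
restriction to the fixed sphere, however, is a non-zero Euler class times the
generator.

\section{Proof of the main result}\label{S4}

We assume $(G_1)$--$(G_3)$ throughout. The proof has two parts:
\emph{Existence} and \emph{Regularity}.

\subsection*{Part 1. Existence}

By \eqref{growth} there is $a_*\ge0$, independent of $T$, such that
$\widetilde\Phi_T\le a_*$ on $E^-\oplus E^0$. Existence rests on two lemmas. In
the first one it is essential that $b$ does not depend on $T$.

\begin{Lem}\label{levels}
For every $a\ge a_*$ there are $b>a$ and $n_0$ such that $J_{n,T}$ has a
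critical value in $[a,b]$ for all $n\ge n_0$ and all $T>0$.
\end{Lem}

\begin{Lem}\label{exist}
For every $L_1\ge L_0$ there is a solution $u\in E$ of \eqref{Pe} with $\vr=0$
and $|u|_p^p\ge L_1$.
\end{Lem}

\begin{proof}[Proof of Lemma \ref{levels}]
For an integer $K\ge3$, put $\sigma=1+1/K$ and consider the recursion
\begin{equation}\label{rec}
x_{i+1}=\sigma^2(x_i+1)+C_2K^{r/(p-r)},\qquad 0\le i<K .
\end{equation}
Let $a_0,\dots,a_K$ be its solution with $a_0=a$. Since $\sigma^{2K}\le e^2$,
we have $a_K\le C(a+K^{p/(p-r)})$. As $r<2$, we can fix $K$ so large that
\begin{equation}\label{choiceK}
a_K<c_3\Big(\frac K{\log^2K}\Big)^{\frac p{p-2}}-C_3 .
\end{equation}

Choose real eigenfunctions $e_1,\dots,e_K\in E^+$ of norm one whose orbits span
mutually orthogonal subspaces. Take $n_0$ such that $e_i\in E_n$ and $d_n>K$
for $n\ge n_0$. On $W=Y_n\times\K^K$, with the Euclidean product norm
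$|\cdot|$, define
\[
h_0(y,z)=y+\sum_{z_i\ne0}|z_i|\,\gamma_ie_i,\qquad
\gamma_i=z_i/|z_i|\in\cG .
\]
This map is continuous and equivariant, and $\|h_0(\xi)\|=|\xi|$. Let $\Lambda$
be the largest eigenvalue among those of the $e_i$. On the image of $h_0$,
\[
J(u)\le\tfrac12\Lambda|u|_2^2-c|u|_p^p+C .
\]
Hence $J^*\circ h_0\le b_0$ for some $b_0>a$ independent of $n$ and $T$. Let
$b_0,\dots,b_K$ solve \eqref{rec}, and put $b=b_K$.

Suppose that $J=J_{n,T}$ has no critical value in $[a,b]$. Let
\[
W_i=\{(y,z)\in W:\ z_{i+1}=\dots=z_K=0\}.
\]
We construct continuous equivariant maps $h_i:W\to E_n$, $0\le i\le K$, such
that
\begin{itemize}
\item[(i)] $h_i=\sigma^ih_0$ on $W_0$ and outside a bounded set;
\item[(ii)] $J^*\circ h_i\le a_i$ on $W_i$, and $J^*\circ h_i\le b_i$ on $W$.
\end{itemize}
The map $h_0$ has these properties. Assume that $h_i$ is given, with $i<K$. The
set $\{a_i\le J\le b_i\}$ is compact and contains no critical point. So the
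negative gradient flow, slowed down near the level $a_i$, gives a deformation
$\varphi_\tau$ of $E_n$, $0\le\tau\le1$, with these properties:
$\varphi_0$ is the identity, $J$ does not increase along the deformation, the
points of $\{J\le a_i\}$ stay fixed, and
\[
\varphi_1(\{J\le b_i\})\subset\{J\le a_i+1\}.
\]
For $\xi=(y,z)$, put $h_{i+1}(\xi)=\sigma h_i(\xi)$ if $z_{i+1}=0$, and
otherwise
\[
h_{i+1}(\xi)=\sigma\,\gamma\,\varphi_\tau\big(\gamma^{-1}h_i(\xi)\big),\qquad
\gamma=\frac{z_{i+1}}{|z_{i+1}|},\quad
\tau=\frac{|z_{i+1}|}{|z_{i+1}|+\dots+|z_K|}.
\]

This map is equivariant. We check its continuity at a point $\xi$ with
$z_{i+1}=0$. If $\xi\notin W_i$, then $\tau\to0$ as one approaches $\xi$. If
$\xi\in W_i$, then by (ii) every $\varphi_\tau$ fixes the whole orbit of
$h_i(\xi)$. In both cases continuity follows from the compactness of $\cG$ and
$[0,1]$. Property (i) persists because $J^*\to-\infty$ at infinity. Property
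(ii) follows from Lemma \ref{asym} and \eqref{rec}, since $\tau=1$ on
$W_{i+1}\setminus W_i$. This completes the induction, and we obtain
\begin{equation}\label{upper}
J\circ h_K\le a_K\quad\text{on }W .
\end{equation}

Take $\rho$ and $\psi$ from Lemma \ref{sphere}. Choose $R>\rho$ so large that
$h_K=\sigma^Kh_0$ for $|\xi|\ge R$. Consider the continuous equivariant map
\[
F:W\times\K^{d-K+1}\to E_n,\qquad
F(\xi,z')=h_K(\xi)-|z'|\,\psi(z'/|z'|),
\]
where the last term is $0$ for $z'=0$. Its domain has dimension
$\dim E_n+\kappa$, and on the fixed subspace $F$ is $\sigma^K$ times the
identity. The boundary of $\{|\xi|\le R\}\times\{|z'|\le1\}$ is equivariantly
homeomorphic to a sphere by radial projection. By Theorem \ref{BU}, $F$ has a
zero $(\xi,z')$ on this boundary. We cannot have $|\xi|=R$, for then
$\|h_K(\xi)\|\ge R>\rho$. Hence $|z'|=1$ and $h_K(\xi)=\psi(z')$. In view of
Lemma \ref{sphere} and \eqref{upper}, this contradicts \eqref{choiceK}.
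\end{proof}

\begin{proof}[Proof of Lemma \ref{exist}]
Choose $a\ge a_*$ with $c_1a-C_1\ge L_1$, and let $b$ be given by Lemma
\ref{levels}. Put $L=\max\{L_1,C_1(b+1)\}$ and fix the radius of the cut-off by
$T=T(L)$, as in Lemma \ref{apriori}. Lemmas \ref{levels} and \ref{limit} yield
a solution of \eqref{Pe} with $L_1\le|u|_p^p\le L$, such that $\vr=0$ or
$\|v\|^2\ge T$. If $\vr>0$, the second alternative contradicts Lemma
\ref{apriori}. Hence $\vr=0$.
\end{proof}

\subsection*{Part 2. Regularity}

\begin{Lem}\label{reg}
Let $u\in E$ solve \eqref{Pe} with $\vr=0$ and $|u|_p^p\ge L_0$. If $g$ is of
class $C^m$, $m\ge1$, then $u\in C^m(\overline\Om)$.
\end{Lem}

\begin{proof}
By Lemma \ref{mono}, $[g_u]\ge1$ everywhere. So \eqref{id2} reads
\[
\phi'=-\mathcal R/[g_u].
\]
The right-hand side is continuous, because $u$ is continuous and $w\in C^1$.
Thus $\phi\in C^1$ and $u\in C^1(\overline\Om)$. Suppose that
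$u\in C^j(\overline\Om)$ with $1\le j<m$. Then $w\in C^{j+1}(\overline\Om)$ by
Lemma \ref{inverse}, so $\mathcal R$ and $[g_u]$ are of class $C^j$. Hence
$\phi\in C^{j+1}$ and $u\in C^{j+1}(\overline\Om)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Lemma \ref{exist} gives weak solutions $u_n$ of \eqref{W} with
$|u_n|_p^p\ge L_0$ and $|u_n|_p\to\infty$. Their regularity follows from Lemma
\ref{reg}, and assertion 3 is \eqref{monoineq} with $\vr=0$. A solution that is
constant in time satisfies $\int_\Om ug=-\int_\Om u_x^2\le0$, so
$|u|_p\le C$ by \eqref{growth}. After discarding finitely many terms, no $u_n$
is constant in time.
\end{proof}

\begin{Rem}
The sign in front of $\Box$ was used only to place the time-independent
functions in $E^-$, and this matters only in case (a) of $(G_3)$. In case (b)
the same proof gives Theorem \ref{main} for $u_{tt}-u_{xx}=g(x,t,u)$, except
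that the solutions are no longer guaranteed to depend on time.
\end{Rem}

\end{document}
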